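\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\title[Pfaffian embeddings in arbitrary step]{A cohomological criterion for Pfaffian embeddings in arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Iso}{Iso}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\begin{abstract}
A Pfaffian map between manifolds with distributions induces at each point a homomorphism $\m\to\n$ of symbol algebras. We ask which homomorphisms arise in this way. Call a homomorphism regular if $H^1(\m,\n)$ vanishes in the degrees that raise weight. We prove that every regular homomorphism is the symbol of a smooth Pfaffian map, whatever the step and the curvature of the two distributions. Regular Pfaffian maps are stable and microflexible. With one horizontal direction to spare they satisfy the parametric $h$-principle, on closed manifolds as well as open ones. On the flat models, regularity is equivalent to infinitesimal microflexibility. In step two the condition is Gromov's $\Omega$-regularity, and for a certain distribution of step three it is Nash's freeness. As an application, every continuous map from a compact filtered manifold to a sufficiently large flag manifold is a uniform limit of Pfaffian embeddings.
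\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
Let $D\subset TM$ and $D'\subset TN$ be distributions whose derived flags have constant rank. Following McMillan \cite{McM}, call a smooth map $f\colon M\to N$ \emph{Pfaffian} if $df(D)\subset D'$. Such a map preserves the derived flags. It therefore has at each point a \emph{symbol}, a homomorphism $\m_x\to\n_{f(x)}$ between the graded nilpotent Lie algebras of Tanaka \cite{Tan}.

The existence problem for Pfaffian embeddings thus has two parts. Finding the homomorphisms between two symbol algebras is a matter of algebra. Deciding which of them come from Pfaffian maps, locally or globally, requires solving a nonlinear differential equation, often with more equations than unknowns. This paper concerns the second part.

\subsection{Motivations}
McMillan solves the problem completely in one case, where $D$ is the derived distribution of a $(2,3,5)$-manifold and $N$ is the space of isotropic $2$-planes in symplectic $\R^6$. The symbols are compatible there, and yet a generic $M$ does not embed. The obstructions are curvature invariants, found by a long sequence of reductions and prolongations. He offers this as a test case of the general existence question, which is also left open by the theory of extrinsic geometry of Doubrov, Machida and Morimoto \cite{DMM}. One would like to be able to tell from the symbol alone that no such obstruction will appear, and then to construct smooth and global solutions.

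The general result of this kind is due to Gromov \cite{PDR,CC}; see Pansu \cite{Pan} for an exposition, and Bhowmick and Datta \cite{BD} for detailed proofs and refinements. His condition of \emph{$\Omega$-regularity} asks that the Levi bracket induce a surjection
\begin{equation}\label{eq:gromov}
D'_{f(x)}\longrightarrow\Hom\bigl(D_x,\;T_{f(x)}N/D'_{f(x)}\bigr).
\end{equation}
This forces $[D',D']=TN$, so it never holds for a target of step three or more. For such targets, the flexibility theorems known to us concern curves \cite{PS,Bho}, or spaces whose horizontal maps can be written down explicitly, such as jet spaces \cite{You}. Citti, Giovannardi and Ritor\'e \cite{CGR} study the related question of deforming a submanifold of fixed degree. In the formal and analytic categories there is Morimoto's weighted Cartan--K\"ahler theory \cite{Mor}.

\subsection{Discussion---the criterion}
We grade symbol algebras by positive weights. A homomorphism $\varphi\colon\m\to\n$ makes $\n$ an $\m$-module. We call $\varphi$ \emph{regular} if every derivation $\m\to\n$ that raises weight is inner. We call it \emph{overregular} if it extends to a regular homomorphism $\m\oplus\R\to\n$, where $\R$ is central of weight one. The main result is roughly as follows; the precise statement is Theorem \ref{thm:main} in Subsection \ref{sec:main}.

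\begin{theorem*}
Every regular homomorphism $\m_x\to\n_y$ is the symbol of a smooth Pfaffian map defined near $x$. The space of Pfaffian maps $M\to N$ with overregular symbols has the weak homotopy type of the space of continuous fields of overregular homomorphisms.
\end{theorem*}

The steps are arbitrary, the symbol algebras may vary from point to point, and $M$ may be closed. Theorem \ref{thm:soft} shows that the criterion is the natural one: on the flat models, regularity holds exactly when infinitesimal deformations extend from compact sets. Theorem \ref{thm:flag} gives a global existence theorem for the osculating maps of \cite{DMM}, with an arbitrary compact source. Darboux's theorem, Gromov's condition \eqref{eq:gromov} and Nash's freeness condition for isometric immersions \cite{Nash} all turn out to be special cases of the criterion.

Regularity is not necessary for an individual embedding to exist. No symbol in McMillan's problem is regular, and he finds that some $(2,3,5)$-manifolds embed nonetheless.

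\subsection{Discussion---the method}
The failure of a map $f$ to be Pfaffian is measured by its \emph{defect} $E(f)$, the part of $df$ that raises weight. In step two, condition \eqref{eq:gromov} gives the linearization of $E$ an algebraic right inverse, and Gromov's implicit function theorem applies. In higher step the defect satisfies a Bianchi identity, so the linearization is in general not onto. We work instead with the sequence formed by the linearization and the Bianchi operator.

This sequence is triangular with respect to weight, and its diagonal part is the complex that computes $H^*(\m,\n)$. Regularity then yields a homotopy operator as a finite Neumann series. That device is borrowed from the constructions of Rumin's complex \cite{Rum} and of the curved BGG sequences \cite{CD}. Off the solution set the sequence is not a complex, but the Bianchi identity shows that the homotopy operator still gives a Newton step with error quadratic in $E(f)$. It is known from Zehnder \cite{Zeh} and Hamilton \cite{Ham} that this suffices for a Nash--Moser iteration. We need a version that is local in $M$, and prove it in full. The global statements then follow from Gromov's theorems on flexible sheaves.

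First cohomology also appears in \cite{DMM}, in the opposite range of degrees, where it governs the invariants of a map already known to exist.

\subsection{The structure of the paper}
Section \ref{sec:background} recalls filtered manifolds, their rescalings, and the sheaf theory that we cite. Section \ref{sec:regular} states the theorems and constructs the Newton step. Section \ref{sec:correction} corrects approximate solutions to exact ones. Theorems \ref{thm:main} and \ref{thm:soft} are proved in Section \ref{sec:existence}. Section \ref{sec:examples} gives examples, including the proof of Theorem \ref{thm:flag}.

\section{Background}\label{sec:background}

\subsection{Filtered manifolds}
A \emph{filtered manifold} is a manifold $M$ with subbundles $0=T^0M\subset T^1M\subset T^2M\subset\cdots$, eventually equal to $TM$, whose sections satisfy $[T^iM,T^jM]\subset T^{i+j}M$. The least $\mu$ with $T^\mu M=TM$ is the \emph{step}. The \emph{symbol algebra} $\m_x=\bigoplus_i T^i_xM/T^{i-1}_xM$ is a graded Lie algebra. Its $i$th summand has \emph{weight} $i$, which is degree $-i$ in \cite{Tan}. We filter $M\times\R$ by giving the new direction weight one.

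Throughout, $M$ and $N$ are filtered manifolds without boundary, with symbol algebras $\m_x$ and $\n_y$, and $N$ has step at least two. A smooth map is \emph{Pfaffian} if $df(T^iM)\subset T^iN$ for all $i$. Its \emph{symbol} is the associated graded of $df$. A Pfaffian map with injective symbols is an immersion.

A local frame of $M$ is \emph{adapted} if its members are given weights so that those of weight at most $i$ span $T^iM$. We regard the dual coframe as a $1$-form $\theta$ with values in a fixed graded vector space $\m=\bigoplus\m_i$. Let $\omega$ be such a coframe on $N$, with values in $\n=\bigoplus\n_j$. The structure equations are
\[
d\theta=-\tfrac12\gamma_M(\theta,\theta),\qquad d\omega=-\tfrac12\gamma_N(\omega,\omega).
\]
The structure functions $\gamma_M,\gamma_N$ send weights $i,j$ to weights at most $i+j$. Their components of weight exactly $i+j$ are the symbol brackets.

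For any smooth map $f$, put $A=f^*\omega$ and $\gamma=\gamma_N\circ f$. Then
\begin{equation}\label{eq:structure}
dA+\tfrac12\gamma(A,A)=0,
\end{equation}
or equivalently $A[X,Y]=X(AY)-Y(AX)+\gamma(AX,AY)$. This shows that the symbol of a Pfaffian map is a homomorphism. It also shows that if $M$ is filtered by the derived flag of $D$, then $f$ is Pfaffian as soon as $df(D)\subset T^1N$. So the definition agrees with that of the introduction.

\subsection{Rescaling to the flat model}\label{sec:rescale}
The \emph{flat model} of a symbol algebra is its simply connected Lie group, with the left invariant filtration. We identify the group with the algebra by the exponential map, so a homomorphism of algebras is itself a Pfaffian map of flat models. The following is standard (compare \cite{Bel}); we include the argument because we need it with parameters.

Use an adapted frame $X_a$, with weights $w_a$, to define coordinates $u\mapsto\exp(u^aX_a)(x)$ near $x\in M$. Let $\delta_t$ act on weight $i$ by $t^i$. The rescaled coframe $\theta_t=\delta_t^{-1}\circ\delta_t^*\theta$ has structure functions
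\[
(\gamma_t)^c_{ab}(u)=t^{w_a+w_b-w_c}\,(\gamma_M)^c_{ab}(\delta_tu),
\]
and these are smooth at $t=0$. The form $\theta_t$ takes the value $u$ on the radial vector at $u$. By Cartan's formula, $\Theta(r)=r\,(\theta_t)_{ru}$ therefore solves
\[
\Theta'=\mathrm{id}-\gamma_t(ru)(u,\Theta),\qquad\Theta(0)=0.
\]
Hence on each bounded set $\theta_t$ extends smoothly to $t=0$, where it is the Maurer--Cartan form of $\m_x$. Write $M_t$ for a bounded open neighborhood of $0$ with the coframe $\theta_t$. For small $t>0$, the map $\delta_t$ identifies $M_t$ with a neighborhood of $x$ as a filtered manifold. Define $N_t$ and $\omega_t$ in the same way about $y\in N$, on a bounded set as large as is needed.

Let $g$ be a Pfaffian germ with $g(x)=y$ and symbol $\varphi$ at $x$, and put $g_t=\delta_t^{-1}g\delta_t$. Then $g_t^*\omega_t=A_t\theta_t$, where the block of $A_t(u)$ from weight $i$ to weight $j$ is $t^{i-j}$ times that of $A(\delta_tu)$. Only blocks with $j\le i$ occur, so $A_t$ is smooth in $t$ and $A_0=\varphi$. The map $g_t$ is recovered from $A_t$ by integration along rays. It follows that
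\begin{equation}\label{eq:blowup}
g_t\to\varphi\quad\text{in }C^\infty\text{ as }t\to0.
\end{equation}
Rescaling does not change the matrix of a symbol. All of this is continuous in any parameters on which the frames and $g$ depend.

\subsection{Flexible sheaves}
Spaces of smooth maps carry the topology of $C^\infty$ convergence on compact sets, and spaces of continuous sections carry the compact-open topology. For a sheaf $\Phi$ and a compact set $K$, let $\Phi(K)$ be the set of germs along $K$. A family of germs is continuous if it is represented by a continuous family on one neighborhood.

A map is a \emph{fibration} if homotopies of compact polyhedra lift, and a \emph{microfibration} if they lift for a short time. The sheaf $\Phi$ is \emph{flexible}, respectively \emph{microflexible}, if $\Phi(K)\to\Phi(L)$ is a fibration, respectively a microfibration, for all compact $L\subset K$. We use three theorems from \cite[Sections 2.2.1--2.2.4]{PDR}.
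\begin{itemize}
\item[(G1)] (Flexibility theorem.) Suppose a microflexible sheaf on $M\times\R$ is invariant under the local diffeomorphisms that commute with the projection to $M$. Then its restriction to $M\times0$ is flexible.
\item[(G2)] (Microextension theorem.) Let $\tilde\Phi\to\Phi$ be a morphism of sheaves on $M$ that is onto on stalks. Suppose that $\tilde\Phi(K)\to\Phi(K)\times_{\Phi(L)}\tilde\Phi(L)$ is a microfibration for all compact $L\subset K$. If $\tilde\Phi$ is flexible, then so is $\Phi$.
\item[(G3)] (Homomorphism theorem.) If a morphism of flexible sheaves is a weak homotopy equivalence on each stalk, then it is one on global sections.
\end{itemize}
The sheaf of continuous sections of a submersion is always flexible.

\section{Regular symbols}\label{sec:regular}

\subsection{The main theorems}\label{sec:main}
All homomorphisms of symbol algebras are understood to preserve weight. Let $C^k=\Hom(\bigwedge^k\m,\n)$. A cochain that sends total weight $i$ to weight $j$ has \emph{excess} $j-i$. Let $C^k_+$ be the sum of the components of positive excess, and $\pi_+$ the projection onto it. Note that $C^0_+=\n$. A homomorphism $\varphi\colon\m\to\n$ defines the Chevalley--Eilenberg differential
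\[
(\partial\xi)(X)=[\varphi X,\xi],\qquad
(\partial\eta)(X,Y)=[\varphi X,\eta Y]-[\varphi Y,\eta X]-\eta[X,Y],
\]
which preserves excess. We say that $\varphi$ is \emph{regular} if
\[
C^0_+\xrightarrow{\ \partial\ }C^1_+\xrightarrow{\ \partial\ }C^2_+
\]
is exact, and \emph{overregular} if it extends to a regular homomorphism $\m\oplus\R\to\n$. If $\n$ has step two, then $C^1_+=\Hom(\m_1,\n_2)$ and $C^2_+=0$, so regularity is condition \eqref{eq:gromov}.

A \emph{formal solution} is a continuous map $f\colon M\to N$ together with a continuous field of homomorphisms $\m_x\to\n_{f(x)}$. A Pfaffian map or formal solution is regular, or overregular, if all of its symbols are.

\begin{theorem}\label{thm:main}
Let $M$ and $N$ be filtered manifolds.
\begin{itemize}
\item[(a)] Every regular homomorphism $\m_x\to\n_y$ is the symbol at $x$ of a Pfaffian map defined near $x$ and sending $x$ to $y$.
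\item[(b)] The sheaf of regular Pfaffian maps is microflexible. If the two filtrations are deformed continuously, then near any compact set a regular Pfaffian map can be deformed with them for a short time.
\item[(c)] Let $W\subset M\times N$ be open. Passage to symbols is a weak homotopy equivalence from the space of overregular Pfaffian maps with graph in $W$ to the space of overregular formal solutions with graph in $W$. The same holds if all symbols are required to be injective.
\item[(d)] If $M$ is compact and $\dim N>2\dim M$, then every regular Pfaffian map with injective symbols is a $C^\infty$ limit of Pfaffian embeddings.
\end{itemize}
\end{theorem}

An \emph{infinitesimal deformation} of a Pfaffian map $f$ is a vector field along $f$ that solves the linearized Pfaffian condition. The next result is the infinitesimal converse of part (b).

\begin{theorem}\label{thm:soft}
Regard a homomorphism $\varphi\colon\m\to\n$ as a Pfaffian map of flat models. Then $\varphi$ is regular if and only if every infinitesimal deformation defined near a compact set agrees near that set with a global one.
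\end{theorem}

Given positive integers $h=(h_0,\dots,h_\mu)$, let $N_h$ be the manifold of flags $F_0\subset\dots\subset F_\mu=\R^{h_0+\dots+h_\mu}$ with $\dim F_i/F_{i-1}=h_i$. It is filtered by letting $T^jN_h$ consist of the infinitesimal motions that send each $F_i$ into $F_{i+j}$. Pfaffian maps to $N_h$ are the osculating maps of \cite{DMM}.

\begin{theorem}\label{thm:flag}
Let $\mu\ge2$, let $M$ be a compact filtered manifold of step at most $\mu$, and let $m_j$ be the rank of $T^jM/T^{j-1}M$. Suppose that the coefficients of $t,t^2,\dots,t^\mu$ in
\[
(h_0+h_1t+\dots+h_\mu t^\mu)\,(1-t)\prod_j(1-t^j)^{m_j}
\]
are all at least $\dim M$. Then every continuous map $M\to N_h$ is a uniform limit of Pfaffian embeddings with injective symbols.
\end{theorem}

The hypothesis holds whenever the $h_i$ increase fast enough.

\subsection{The algebra of regular homomorphisms}

\begin{lemma}\label{lem:algebra}
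Let $\varphi\colon\m\to\n$ be regular.
\begin{itemize}
\item[(i)] $H^2(\m,\n)$ vanishes in excess zero.
\item[(ii)] The restriction of $\varphi$ to any graded subalgebra is regular.
\item[(iii)] $\varphi$ is injective on $\m_1$.
\end{itemize}
\end{lemma}

\begin{proof}
The enveloping algebra $\U$ of $\m$ is connected and graded. The part of $H^k(\m,\n)$ of excess $e$ is dual to the part of $\Tor_k^{\U}(\R,\n^*)$ of weight $-e$. So regularity says that $\Tor_1$ has only nonnegative weights. Now $\Tor_k$ is the space of generators of the $k$th term of the minimal graded free resolution of $\n^*$. By minimality, the lowest weight of a generator strictly increases with $k$. Hence $\Tor_2$ has only positive weights, which proves (i).

The same description shows that $\varphi$ is regular exactly when $\n^*$ is the quotient of a graded free module by a submodule having only nonnegative weights. Indeed the minimal free cover has this property if $\varphi$ is regular. Conversely, if $J$ is such a submodule, then $\Tor_1$ embeds in $J/\m J$. Since $\U$ is free over the enveloping algebra of any graded subalgebra, (ii) follows.

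For (iii), let $\n_\mu$ be the top summand of $\n$, so that $\mu\ge2$. Every element of $\Hom(\m_1,\n_\mu)$ is a cocycle of positive excess, and hence a coboundary. But coboundaries vanish on $\ker\varphi$.
\end{proof}

In particular, overregular implies regular. Moreover, a regular extension to $\m\oplus\R$ of an injective homomorphism is again injective.

\begin{lemma}\label{lem:manifold}
Suppose that the brackets of $\m$ and $\n$ depend smoothly on a point $z$ of a manifold $Z$. Regularity and overregularity are open conditions on the set of pairs $(z,\varphi)$ with $\varphi$ a homomorphism. The regular pairs form a manifold that submerses to $Z$.
\end{lemma}

\begin{proof}
In a family of complexes, exactness at a given term is an open condition, and where it holds the two adjacent maps have locally constant rank. So regularity is open, and the centralizers $\ker(\partial|_{\n_1})$ form a vector bundle over the regular pairs. An extension of $\varphi$ to $\m\oplus\R$ is the same as a vector of this bundle, so overregularity is open too.

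The last statement follows as in \cite{NR}. For $\psi\in C^1$ of excess zero, put $J(z,\psi)(X,Y)=[\psi X,\psi Y]-\psi[X,Y]$. The Jacobi identities give $\partial_{z,\psi}J(z,\psi)=0$, where $\partial_{z,\psi}$ is defined by the same formula as for a homomorphism. Fix a regular pair, and let $p$ be a projection of the $2$-cochains of excess zero onto the coboundaries of this pair. By Lemma \ref{lem:algebra}(i), the map $(p,\partial_{z,\psi})$ is injective on these cochains at the fixed pair, and hence nearby. So $J=0$ is locally equivalent to $pJ=0$. The derivative of $pJ$ with respect to $\psi$ is $\partial$, which is onto the coboundaries.
\end{proof}

\subsection{The defect and its Bianchi identity}
Fix adapted coframes $\theta$ and $\omega$. By means of $\theta$, an $\n$-valued $k$-form on $M$ is a function with values in $C^k$. Let $\Omega^k_+$ be the space of such forms with values in $C^k_+$. For an arbitrary smooth map $f$, with $A=f^*\omega$, define the \emph{defect}
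\[
E=E(f)=\pi_+A\in\Omega^1_+ .
\]
Thus $f$ is Pfaffian exactly when $E(f)=0$. Define also
\[
d_f\colon\Omega^k_+\to\Omega^{k+1}_+,\qquad d_f\eta=\pi_+\bigl(d\eta+\gamma(A-E,\eta)\bigr).
\]
No term of $d_f$ raises excess, and the terms that differentiate the coefficients of $\eta$ strictly lower it. So the part $\partial_f$ of $d_f$ that preserves excess is algebraic. It depends only on the $1$-jet of $f$. When $f$ is Pfaffian, $\partial_f$ is the Chevalley--Eilenberg differential of its symbol.

Write $O(E)$ for a linear differential operator applied to $E$, and $O(E^2)$ for a bilinear differential operator applied to $(E,E)$. The coefficients are required to be smooth functions of a finite jet of $f$. If a formula contains a section $\xi$, then its $O(E)$ term is also a linear differential operator in $\xi$.

Identify a vector field along $f$ with its image $\xi\in\Omega^0_+$ under $\omega$. By Cartan's formula, the variation of $A$ along $\xi$ is $d\xi+\gamma(A,\xi)$. Hence
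\begin{equation}\label{eq:linearization}
E'(f)\xi=d_f\xi+\pi_+\gamma(E,\xi).
\end{equation}
In particular, the infinitesimal deformations of a Pfaffian map are the solutions of $d_f\xi=0$.

Next substitute $A=(A-E)+E$ in \eqref{eq:structure} and apply $\pi_+$. The terms that involve only $A-E$ have no component of positive excess. What remains is the Bianchi identity
\begin{equation}\label{eq:bianchi}
d_fE=-\tfrac12\pi_+\gamma(E,E).
\end{equation}
This holds for every $f$, so we may differentiate it along $\xi$. Each resulting term other than $d_f(E'(f)\xi)$ retains a factor of $E$. Together with \eqref{eq:linearization}, this gives
\begin{equation}\label{eq:square}
d_fd_f\xi=O(E)\qquad\text{for }\xi\in\Omega^0_+ .
\end{equation}

\subsection{The Newton step}\label{sec:newton}
Fix a regular homomorphism $\varphi\colon\m_x\to\n_y$. Choose inner products on the $C^k_+$ that make distinct excesses orthogonal, and let $\partial^*$ be the adjoint of the differential of $\varphi$. It is a constant linear map that preserves excess, and $\partial^*\partial^*=0$. On $\Omega^1_+$ define
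\[
\Box_f=d_f\partial^*+\partial^*d_f,\qquad \Delta_f=\partial_f\partial^*+\partial^*\partial_f .
\]
Call a $1$-jet \emph{admissible} if $\Delta_f$ is invertible there. This is an open condition. By regularity and finite dimensional Hodge theory, it holds at every Pfaffian $1$-jet with symbol $\varphi$.

Let $f$ have admissible $1$-jets. The operator $\Delta_f^{-1}(\Box_f-\Delta_f)$ strictly lowers excess, so it is nilpotent on $\Omega^1_+$. Therefore $\Box_f$ has a two-sided inverse, given by a finite Neumann series. This inverse is a \emph{differential} operator, with coefficients smooth in a finite jet of $f$. Put
\[
H_f=\partial^*\Box_f^{-1},\qquad V(f)=-H_fE(f),\qquad \Pi_f=1-H_fd_f .
\]

\begin{proposition}\label{prop:newton}
For $f$ with admissible $1$-jets,
\begin{align}
E(f)+E'(f)V(f)&=O(E^2),\label{eq:newton}\\
E'(f)\Pi_f\xi&=O(E).\label{eq:projector}
\end{align}
If $\xi$ takes values in $\n_1$, then so does $\Pi_f\xi$, and $\Pi_f\xi$ depends only on the value of $\xi$ and the $1$-jet of $f$.
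\end{proposition}

\begin{proof}
For $\eta\in\Omega^1_+$ put $\zeta=\eta-d_fH_f\eta$. By the definition of $\Box_f$ we have $\zeta=\partial^*d_f\Box_f^{-1}\eta$. So $\partial^*\zeta=0$, and hence $\Box_f\zeta=\partial^*d_f\zeta$. That is,
\[
\eta-d_fH_f\eta=\Box_f^{-1}\partial^*\bigl(d_f\eta-d_fd_fH_f\eta\bigr).
\]
For $\eta=E$, the right side is $O(E^2)$ by \eqref{eq:bianchi} and \eqref{eq:square}. For $\eta=d_f\xi$, the left side is $d_f\Pi_f\xi$ and the right side is $O(E)$ by \eqref{eq:square}. The two formulas now follow from \eqref{eq:linearization}. The last statement holds because in excess one, the lowest positive excess, $d_f=\partial_f$ and $\Box_f=\Delta_f$.
\end{proof}

When $f$ is Pfaffian, \eqref{eq:projector} says that $\Pi_f$ is a differential projector onto the infinitesimal deformations of $f$.

\section{Correction of approximate solutions}\label{sec:correction}

\subsection{The iteration}
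In this subsection we work in coordinates and use only the form of \eqref{eq:newton}. Let $E$ be any smooth first order differential operator on maps between Euclidean spaces, defined on an open set of admissible $1$-jets. Let $V$ be an operator defined on the same maps, with
\begin{equation}\label{eq:hypothesis}
V(f)=O(E),\qquad E(f)+E'(f)V(f)=O(E^2).
\end{equation}
Let $S$ be a compact metric space and $S_0\subset S$ a closed subset. All of the operators may depend on $s\in S$, with coefficients continuous in the $C^\infty$ topology.

\begin{lemma}\label{lem:iteration}
Let $B\subsetneq B'$ be concentric closed balls, and let $\varepsilon>0$. Let $f_s$ be a continuous family of smooth maps on $B'$ with admissible $1$-jets, such that $E(f_s)=0$ for $s\in S_0$. Then for $s$ near $S_0$ there is a continuous family of smooth solutions of $E(g_s)=0$ on $B$, with $g_s(x)=f_s(x)$ whenever $E(f_s)$ vanishes on the $\varepsilon$-ball about $x$. Either of the following can also be arranged.
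\begin{itemize}
\item[(i)] Suppose the balls are centered on a coordinate hyperplane $\{\tau=0\}$, along which every $E(f_s)$ vanishes to infinite order. Then $g_s=f_s$ on this hyperplane.
\item[(ii)] Suppose $S$ is a Euclidean ball, $S_0=\{0\}$, the operators do not depend on $s$, and $f_s$ is $C^1$ in $s$ with $\partial_sE(f_s)=0$ at $s=0$. Then $g_s$ is $C^1$ in $s$, and $\partial_sg_s=\partial_sf_s$ at $s=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\|\cdot\|_j$ for the $C^j$ norm on a concentric ball between $B$ and $B'$. The interpolation inequalities hold uniformly on these balls. Let $\ell\ge1$ bound the orders of all operators and jets in \eqref{eq:hypothesis}, including the total order of $V$. There is $\kappa>0$ such that, whenever $f$ and $f+u$ lie within $\kappa$ of $f_s$ in the $C^\ell$ norm, they are admissible and
\begin{gather}
\|E(f)\|_j+\|V(f)\|_j\le c_j\bigl(1+\|f\|_{j+\ell}\bigr),\qquad \|V(f)\|_0\le c\|E(f)\|_\ell,\label{eq:tame}\\
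\|E(f+u)\|_0\le c\bigl(\|E(f)\|_\ell^2+\|u-V(f)\|_1+\|u\|_1^2\bigr).\label{eq:taylor}
\end{gather}
The first inequality is Moser's estimate for compositions. The others follow from \eqref{eq:hypothesis} and Taylor's formula.

Choose a smooth kernel supported in the unit ball, with integral one and vanishing moments of orders $1$ to $5$. Let $\Sigma_\lambda$ be convolution with this kernel at scale $1/\lambda$. It decreases the radius of the domain by $1/\lambda$, and
\begin{equation}\label{eq:smoothing}
\|\Sigma_\lambda u\|_{j+i}\le c_{i,j}\lambda^i\|u\|_j\quad(i\ge0),\qquad
\|\Sigma_\lambda u-u\|_1\le c\lambda^{-6}\|u\|_7 .
\end{equation}
Given $\lambda_0\ge2$, define
\[
\lambda_{k+1}=\lambda_k^{5/4},\qquad f^0=f_s,\qquad f^{k+1}=f^k+\Sigma_{\lambda_k}V(f^k).
\]
Take $\lambda_0$ so large that $\sum\lambda_k^{-1}$ is less than both $\varepsilon$ and the difference of the two radii. The constants below do not depend on $k$, $s$ or $\lambda_0$.

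We claim that if $\lambda_0$ is large and $\|E(f_s)\|_0\le\lambda_0^{-8}$, then for all $k$
\begin{equation}\label{eq:induction}
\|f^k-f_s\|_\ell\le\kappa,\qquad \|E(f^k)\|_0\le\lambda_k^{-8}.
\end{equation}
Assume this up to the index $k$. For $j\ge\ell$ and $i<k$, \eqref{eq:tame} and \eqref{eq:smoothing} give $1+\|f^{i+1}\|_j\le c_j\lambda_i^\ell(1+\|f^i\|_j)$. We have $\prod_{i<k}\lambda_i\le\lambda_k^4$, and $\lambda_k$ grows faster than any exponential in $k$. It follows that
\[
\|f^k\|_j\le c_j\lambda_k^{5\ell}\qquad\text{for every }j .
\]
By \eqref{eq:tame}, the same bounds hold for $E(f^k)$ and $V(f^k)$. The exponent does not depend on $j$. So interpolation between the $C^0$ norm and a sufficiently high norm gives, in turn,
\begin{equation}\label{eq:decay}
\|E(f^k)\|_j\le c_j\lambda_k^{-7},\qquad \|V(f^k)\|_0\le c\lambda_k^{-7},\qquad \|V(f^k)\|_j\le c_j\lambda_k^{-6}
\end{equation}
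for every $j$. These hold at all earlier indices too. Hence $\|f^{k+1}-f_s\|_\ell\le c\sum_i\lambda_i^{-6}\le\kappa$ when $\lambda_0$ is large. Then \eqref{eq:taylor}, \eqref{eq:smoothing} and \eqref{eq:decay} give
\[
\|E(f^{k+1})\|_0\le c\lambda_k^{-12}\le\lambda_k^{-10}=\lambda_{k+1}^{-8},
\]
again for large $\lambda_0$. This proves \eqref{eq:induction}.

Fix such a $\lambda_0$. The condition $\|E(f_s)\|_0\le\lambda_0^{-8}$ holds for $s$ near $S_0$. By \eqref{eq:decay}, the iterates converge on $B$ in every $C^j$ norm, uniformly in $s$, to solutions $g_s$. Each iterate is continuous in $s$, so $g_s$ is too. Suppose $E(f_s)=0$ on the $\varepsilon$-ball about $x$. Since $V(f)=O(E)$, induction gives $f^k=f_s$ on the ball about $x$ of radius $\varepsilon-\sum_{i<k}\lambda_i^{-1}$. Hence $g_s(x)=f_s(x)$.

For (i), let $\chi$ be a compactly supported function equal to one on $[-2,2]$, and replace $\Sigma_\lambda u$ by $\Sigma_\lambda\bigl((1-\chi(\lambda\tau))u\bigr)$. If $u$ vanishes to infinite order along the hyperplane, then Taylor's formula gives $\|\chi(\lambda\tau)u\|_j\le c_{i,j}\lambda^{-i}\|u\|_{j+i}$. So \eqref{eq:smoothing} still holds for such $u$. Each iterate now equals $f_s$ near the hyperplane. Hence each $V(f^k)$ vanishes to infinite order along it, and the proof goes through unchanged.

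For (ii), introduce one more unknown $\dot f$ for each coordinate of $s$, and consider
\[
\hat E(f,\dot f)=\bigl(E(f),E'(f)\dot f\bigr),\qquad \hat V(f,\dot f)=\bigl(V(f),V'(f)\dot f\bigr).
\]
Differentiating \eqref{eq:hypothesis} shows that $\hat E$ and $\hat V$ also satisfy \eqref{eq:hypothesis}. Run their iteration from $(f_s,\partial_sf_s)$, which is an exact solution at $s=0$. The iterates are $(f^k,\partial_sf^k)$. They converge uniformly for small $s$, and are stationary at $s=0$.
\end{proof}

\subsection{The formal Cauchy problem}
We return to the Pfaffian equation. Let $M=M'\times I$, where $I$ is an open interval about $0$ with coordinate $\tau$. Use a frame made up of an adapted frame of $M'$ and $\partial_\tau$. The defect of a map $F$ then has two parts. One is the defect $E_{M'}(F)$ of the slices $F(\cdot,\tau)$. The other is the part of $\omega(\partial_\tau F)$ of weight at least two.

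\begin{lemma}\label{lem:cauchy}
Let $\varepsilon>0$, and let $F_s$, $s\in S$, be a continuous family of smooth maps on a closed coordinate ball centered on $\{\tau=0\}$. Suppose that all slices have admissible $1$-jets, and that each $F_s(\cdot,0)$ is Pfaffian. Then there is a continuous family $\hat F_s$, equal to $F_s$ at $\tau=0$, whose defects vanish to infinite order along $\tau=0$. Moreover $\hat F_s=F_s$ at any point on whose $\varepsilon$-ball $F_s$ is Pfaffian.
\end{lemma}

\begin{proof}
Omit $s$ from the notation. Let $\xi$ be the weight one part of $\omega(\partial_\tau F)$, and let $\Pi$ be the operator of Proposition \ref{prop:newton} for the slices. The problem
\begin{equation}\label{eq:cauchy}
\omega(\partial_\tau f)=\Pi_f\xi,\qquad f(\cdot,0)=F(\cdot,0)
\end{equation}
has a unique solution as a formal power series in $\tau$. Its coefficients are smooth on the slice $\tau=0$ and continuous in $s$. Let $\sum_{k\ge1}a_k\tau^k$ be the difference between this series and the Taylor series of $F$. Put
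\[
\hat F=F+\sum_{k\ge1}\chi(\nu_k\tau)\,a_k\tau^k ,
\]
where $\chi$ is a cutoff function equal to one near zero. As in Borel's lemma, choose the $\nu_k$ so large that the sum converges in $C^\infty$, uniformly in $s$, and is supported in $|\tau|<\varepsilon$.

Since $\Pi_f\xi$ has weight one, the second part of the defect of $\hat F$ vanishes to infinite order at $\tau=0$. By \eqref{eq:projector}, the equation $\partial_\tau E_{M'}(\hat F)=O(E_{M'}(\hat F))$ holds to infinite order, and its right side differentiates only along $M'$. As $E_{M'}(\hat F)$ vanishes at $\tau=0$, so do all of its $\tau$-derivatives, by induction.

Finally, suppose that $F$ is Pfaffian near $(x,0)$. There $\omega(\partial_\tau F)=\xi$ is an infinitesimal deformation of each slice, so $\Pi_F\xi=\xi$. Thus $F$ itself solves \eqref{eq:cauchy}, and every $a_k$ vanishes near $x$.
\end{proof}

\subsection{The global correction}
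Give $M$ an auxiliary Riemannian metric.

\begin{proposition}\label{prop:correction}
Suppose that the filtrations of $M$ and $N$, and smooth maps $F_s\colon M\to N$, depend continuously on $s\in S$. Suppose that $F_s$ is Pfaffian and regular for $s\in S_0$. Let $K\subset M$ be compact and $\varepsilon>0$.

Then for $s$ near $S_0$ there is a continuous family of smooth maps $G_s\colon M\to N$, Pfaffian and regular on a fixed neighborhood of $K$, with $G_s(x)=F_s(x)$ whenever $F_s$ is Pfaffian on the $\varepsilon$-ball about $x$. Either of the following can also be arranged.
\begin{itemize}
\item[(i)] If $M=M'\times I$, $K\subset M'\times0$, and every $F_s(\cdot,0)$ is Pfaffian, then $G_s(\cdot,0)=F_s(\cdot,0)$.
\item[(ii)] Suppose $S$ is a Euclidean ball, $S_0=\{0\}$, the filtrations are fixed, and $F_s$ is $C^1$ in $s$. If its derivatives at $s=0$ are infinitesimal deformations, then $G_s$ is $C^1$ in $s$ with the same derivatives at $s=0$.
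\end{itemize}
\end{proposition}

\begin{proof}
Each point of $S_0\times K$ has a neighborhood $S_i\times B_i'$, with $S_i$ compact and $B_i'$ a closed coordinate ball centered on $K$, on which the following hold. All the $F_s$ take values in one chart of $N$. There are adapted frames that depend continuously on $s$. The $1$-jets of the $F_s$ are admissible for one choice of $\partial^*$.

Let $B_i$ be a smaller concentric ball. Choose cutoff functions $\beta_i(s)$ and $\chi_i(x)$, supported in the interiors of $S_i$ and $B_i$, and equal to one near the given point. By compactness we need only finitely many $i$ for the interiors of the sets $\{\beta_i\chi_i=1\}$ to cover $S_0\times K$.

Take these indices in turn. At the $i$th step, apply Lemma \ref{lem:iteration} to the current family $F_s$ on $S_i\times B_i'$, with a small $\varepsilon'$ in place of $\varepsilon$. Its hypothesis \eqref{eq:hypothesis} holds by Proposition \ref{prop:newton}. Replace $F_s$ by
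\[
F_s+\beta_i(s)\chi_i\,(g_s-F_s),
\]
and shrink $S$ to a compact neighborhood of $S_0$. The family is unchanged for $s\in S_0$, so the next step is again possible.

The $i$th step makes the family Pfaffian on the interior of $\{\beta_i\chi_i=1\}$. It changes nothing at a point on whose $\varepsilon'$-ball the family was already Pfaffian. The number of steps is fixed in advance. So for small enough $\varepsilon'$, the final family $G_s$ is Pfaffian on a neighborhood of $S_0\times K$ and has the stated locality. It is regular near $S_0\times K$ because regularity is open.

For (i), the slices of $F_s$ are regular for $s\in S_0$, by Lemma \ref{lem:algebra}(ii). We may therefore choose the neighborhoods, in product coordinates, so that the slices are admissible as well. At each step obtain $g_s$ by applying Lemma \ref{lem:cauchy} and then Lemma \ref{lem:iteration}(i). For (ii), take $S_i=S$ small and $\beta_i=1$, and use Lemma \ref{lem:iteration}(ii).
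\end{proof}

\section{Existence and flexibility}\label{sec:existence}
Embed $N$ in a Euclidean space, and let $\rho$ be the retraction of a tubular neighborhood onto $N$.

\subsection{Local existence}
We prove Theorem \ref{thm:main}(a). Let $\varphi\colon\m_x\to\n_y$ be regular, and rescale about $x$ and $y$ as in Subsection \ref{sec:rescale}. Consider the triples $(t,z,\psi)$, where $z\in N_t$ and $\psi$ is a regular homomorphism from $\m_x$ to the symbol algebra of $N_t$ at $z$. By Lemma \ref{lem:manifold} they form a manifold on which $t$ is a submersion. Choose coordinates $(t,p)$ on it near $(0,0,\varphi)$, with $p$ in a closed ball $P$, so that the curve $t\mapsto(t,0,\varphi)$ is given by $p=0$.

If $(0,z,\psi)$ has coordinates $(0,p)$, define $F_{p,t}(u)=z\cdot\psi(u)$, using the group law of the flat model $\n_y$. At $t=0$ this is a regular Pfaffian map, with value $z$ and symbol $\psi$ at the origin. Apply Proposition \ref{prop:correction} with $S_0=P\times0$ and $K=\{0\}$. For small $t\ge0$ we obtain maps $G_{p,t}\colon M_t\to N_t$, Pfaffian and regular near the origin, with $G_{p,0}=F_{p,0}$.

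The value and symbol of $G_{p,t}$ at the origin have coordinates $(t,q_t(p))$. Here $q_t$ is continuous, and it tends uniformly to the identity of $P$ as $t\to0$. By Brouwer's theorem, for small $t>0$ there is $p$ with $q_t(p)=0$. Then $\delta_tG_{p,t}\delta_t^{-1}$ is the required map.

\subsection{Microflexibility}
We prove Theorem \ref{thm:main}(b). Let $L\subset K$ be compact. Let $f_p$ be a family of regular Pfaffian maps near $K$, parametrized by a compact polyhedron $P$, and let $f_{p,t}$ be a homotopy of such maps near $L$ with $f_{p,0}=f_p$. Choose a cutoff function $\chi$, equal to one near $L$ and supported where the homotopy is defined. For small $t$ put
\[
F_{p,t}=\rho\bigl(\chi f_{p,t}+(1-\chi)f_p\bigr).
\]
Apply Proposition \ref{prop:correction} with $S_0=P\times0$ and small $\varepsilon$. The result is regular and Pfaffian near $K$, equals $f_p$ at $t=0$, and equals $f_{p,t}$ near $L$. This is microflexibility. The second assertion of (b) is Proposition \ref{prop:correction} with $F_s$ independent of $s$.

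\subsection{The \texorpdfstring{$h$}{h}-principle}
We prove Theorem \ref{thm:main}(c). Let $\mathcal R$ be the set of triples $(x,y,\varphi)$ with $(x,y)\in W$ and $\varphi\colon\m_x\to\n_y$ overregular. By Lemma \ref{lem:manifold}, the projection $\mathcal R\to M$ is a submersion. Let $\Psi$ be its sheaf of continuous sections, and let $\Phi$ be the sheaf of Pfaffian maps with symbols in $\mathcal R$. Let $\tilde\Phi$ be the sheaf on $M\times\R$ of regular Pfaffian maps $f$ with $(x,f(x,\tau))\in W$. For the injective version of the theorem, require injective symbols in all of these. By (G3), it suffices to show that $\Phi$ is flexible and that $\Phi\to\Psi$ is a weak equivalence on stalks.

\emph{Flexibility.} The sheaf $\tilde\Phi$ is microflexible by part (b), since the additional conditions are open. Diffeomorphisms that commute with the projection to $M$ preserve the filtration of $M\times\R$, so they act on $\tilde\Phi$. By (G1), $\tilde\Phi|_{M\times0}$ is flexible. Restriction of maps gives a morphism $\tilde\Phi|_{M\times0}\to\Phi$, and we check the two hypotheses of (G2).

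Let $g$ be a germ in $\Phi(x)$, with symbol $\varphi$ at $x$. Choose $v\in\n_1$ so that $(u,\tau)\mapsto\varphi(u)+\tau v$ is a regular homomorphism. It is injective if $\varphi$ is. Rescale, and define maps $M_t\times I\to N_t$ by $F_t(u,\tau)=g_t(u)+\tau v$. By \eqref{eq:blowup} this family is continuous at $t=0$, where it is the regular homomorphism just chosen. For small $t>0$, Proposition \ref{prop:correction}(i) gives a regular Pfaffian germ $G_t$, close to $F_0$, with $G_t(\cdot,0)=g_t$. Undoing the rescaling, we see that the morphism is onto on stalks.

Now let $L\subset K\subset M$ be compact. A lifting problem for the map in (G2) consists of families $f_p\in\tilde\Phi(K\times0)$, $g_{p,t}\in\Phi(K)$ and $f_{p,t}\in\tilde\Phi(L\times0)$, which agree wherever two of them can be compared. With $\chi$ a cutoff function about $L$ as before, put
\[
F_{p,t}(x,\tau)=\rho\Bigl(\chi(x)f_{p,t}(x,\tau)+\bigl(1-\chi(x)\bigr)\bigl(f_p(x,\tau)+g_{p,t}(x)-g_{p,0}(x)\bigr)\Bigr).
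\]
This equals $f_p$ at $t=0$, equals $g_{p,t}$ at $\tau=0$, and equals $f_{p,t}$ near $L\times0$. For small $t$, Proposition \ref{prop:correction}(i) makes it Pfaffian near $K\times0$ and keeps all three properties. This is the required lift. By (G2), $\Phi$ is flexible.

\emph{The stalks.} Fix $x\in M$. Since $\mathcal R\to M$ is a submersion, it is a product near each compact subset of the fiber $\mathcal R_x$. So evaluation $\Psi(x)\to\mathcal R_x$ is a weak equivalence, and it remains to show the same for $\Phi(x)\to\mathcal R_x$.

Let $(y_p,\varphi_p)\in\mathcal R_x$ depend continuously on $p$ in a closed disc $P$. Let $g_p\in\Phi(x)$, for $p\in\partial P$, be a continuous family with these values and symbols. We must extend the family $g_p$ over $P$, so that its values and symbols are homotopic to $(y_p,\varphi_p)$ relative to $\partial P$. After reparametrizing $P$, we may assume that the $g_p$ are given on a collar of $\partial P$.

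As $P$ is contractible, there are adapted frames near $y_p$ that depend continuously on $p$. Use them to rescale. Let $\beta$ be a continuous function on $P$, supported in the collar and equal to one on $\partial P$, and put
\[
F_{p,t}=\beta(p)\,(g_p)_t+\bigl(1-\beta(p)\bigr)\varphi_p .
\]
By \eqref{eq:blowup}, this family is continuous at $t=0$ with $F_{p,0}=\varphi_p$. Proposition \ref{prop:correction} gives maps $G_{p,t}$, Pfaffian near the origin, that equal $F_{p,t}$ if $t=0$ or $p\in\partial P$.

For $t>0$ the germs $\delta_tG_{p,t}\delta_t^{-1}$ are Pfaffian germs from $M$ to $N$, and they equal $g_p$ for $p\in\partial P$. Their values and symbols at $x$ tend uniformly to $(y_p,\varphi_p)$ as $t\to0$. So for small $t$ they lie in $\Phi(x)$ and give the extension, and letting $t$ decrease to zero gives the homotopy.

\subsection{Removal of double points}
We prove Theorem \ref{thm:main}(d). Let $f$ be a regular Pfaffian map and $x\in M$. We claim that the infinitesimal deformations supported in any given neighborhood of $x$ take every value at $x$.

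To see this, rescale, so that $f_t\to\varphi$. A right invariant vector field on the flat model $\n_{f(x)}$ restricts to an infinitesimal deformation $\zeta$ of $\varphi$, and $\zeta(0)$ is arbitrary. Let $\chi$ be a cutoff function equal to one near the origin. Then $\Pi_{f_t}(\chi\zeta)$ is a compactly supported infinitesimal deformation of $f_t$, whose value at the origin tends to $\zeta(0)$. Taking a basis of such $\zeta$ and small $t$ proves the claim.

Now let $K_1,K_2\subset M$ be disjoint compact sets. By the claim there are infinitesimal deformations $\xi_1,\dots,\xi_k$ that vanish near $K_2$ and span $f^*TN$ along $K_1$. Apply Proposition \ref{prop:correction}(ii) to $F_s=\rho(f+\sum s_i\xi_i)$, with $K=M$. The $C^1$ map
\[
(s,x_1,x_2)\mapsto\bigl(G_s(x_1),G_s(x_2)\bigr)
\]
is transverse to the diagonal near $0\times K_1\times K_2$. There the preimage of the diagonal has dimension $k+2\dim M-\dim N<k$, so its projection to the $s$-space has measure zero. Thus $G_s(K_1)$ and $G_s(K_2)$ are disjoint for some arbitrarily small $s$.

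Since $f$ is an immersion of a compact manifold, there is $r>0$ such that no map $C^1$-close to $f$ identifies two distinct points at distance less than $r$. Cover the pairs at distance at least $r$ by finitely many products $K_1\times K_2$. Treating these one after another, by smaller and smaller perturbations, gives an embedding. This completes the proof of Theorem \ref{thm:main}.

\subsection{The necessity of regularity}
We prove Theorem \ref{thm:soft}. Let $G$ be the flat model of $\m$, and use left invariant frames. Then $d_\varphi\xi$ is the sum of $\partial\xi$ and constant multiples of left invariant derivatives of components of $\xi$. If $\varphi$ is regular and $\xi$ is an infinitesimal deformation near a compact set, then $\Pi_\varphi(\chi\xi)$ is a global extension for a suitable cutoff function $\chi$.

Conversely, assume the extension property, and let $\eta\in C^1_+$ be a cocycle. As a left invariant form, $\eta$ is closed for the flat connection $d+[\varphi\theta,\cdot\,]$. Since $G$ is simply connected, $\eta$ is exact, and so $d_\varphi\xi_0=\eta$ for some $\xi_0$ on $G$. Call a function \emph{uniformly bounded} if it and each of its iterated left invariant derivatives are bounded.

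It suffices to find a uniformly bounded solution of $d_\varphi\xi=\eta$. Indeed, the nilpotent group $G$ is amenable, and a right invariant mean annihilates the left invariant derivatives of uniformly bounded functions. So the mean $\bar\xi\in\n$ of $\xi$ satisfies $\partial\bar\xi=\eta$, and $\varphi$ is regular.

First we make the extension property uniform. Let $\mathcal D(O)$ be the Fr\'echet space of infinitesimal deformations on an open set $O$, and let $K\subset O$ be compact. The pairs in $\mathcal D(O)\times\mathcal D(G)$ that agree on $K$ form a Fr\'echet space, which by assumption projects onto $\mathcal D(O)$. Bounded subsets of $\mathcal D(O)$ are relatively compact, and compact sets lift through surjections of Fr\'echet spaces. Hence the members of a bounded subset of $\mathcal D(O)$ agree on $K$ with members of a bounded subset of $\mathcal D(G)$.

Give $G$ a left invariant Riemannian metric. Choose a maximal $1$-separated set, and divide it into finitely many $5$-separated classes $\Gamma_1,\dots,\Gamma_k$. This is possible because balls of radius $5$ contain boundedly many of its points. Fix radii $2>r_1>\dots>r_k>1$. Let $O_j(r)$ be the union of the open $r$-balls about the points of $\Gamma_1\cup\dots\cup\Gamma_j$. We construct a uniformly bounded solution on $O_j(r_j)$ by induction on $j$. For $j=1$, use left translates of $\xi_0$.

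Let $\xi$ be such a solution on $O_{j-1}(r_{j-1})$. Cover the $2$-ball about the identity by finitely many closed balls of radius $\varepsilon$, where $4\varepsilon<r_{j-1}-r_j$. For $a\in\Gamma_j$, let $K_a$ be the union of those that meet $a^{-1}O_{j-1}(r_j)$. Its open $\varepsilon$-neighborhood $K_a'$ lies in $a^{-1}O_{j-1}(r_{j-1})$.

Only finitely many pairs $(K_a,K_a')$ occur. For each of them, the differences $\xi(a\,\cdot)-\xi_0$ form a bounded subset of $\mathcal D(K_a')$. So these differences agree on $K_a$ with elements $\zeta_a$ of one bounded subset of $\mathcal D(G)$. Define the new solution to be $\xi$ on $O_{j-1}(r_j)$, and $(\xi_0+\zeta_a)(a^{-1}\,\cdot)$ on the $r_j$-ball about each $a\in\Gamma_j$. These balls are disjoint, the definitions agree on overlaps, and the result is uniformly bounded. Since $O_k(r_k)=G$, the proof is complete.

\section{Examples}\label{sec:examples}

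\subsection{Flag manifolds}
We prove Theorem \ref{thm:flag}. At a given flag, put $V_i=F_i/F_{i-1}$ and $V=\bigoplus V_i$. The symbol algebra of $N_h$ is the part of $\End V$ of positive weight. So a homomorphism $\m_x\oplus\R\to\n$ is the structure on $V$ of a graded module over the enveloping algebra $\U$ of $\m_x\oplus\R$. A cochain of positive excess with values in $\End V$ takes its values in $\n$. Regularity therefore says that $\Ext^1_{\U}(V,V)$ vanishes in positive weight.

Suppose that $V$ is the quotient of a graded free module by its part $J$ of weight greater than $\mu$. Then $\Ext^1_{\U}(V,V)$ is a quotient of $\Hom_{\U}(J,V)$. A map $J\to V$ of positive weight is zero, because $V$ has no weights above $\mu$. So such a module structure is regular.

Now let $f_0\colon M\to N_h$ be continuous, and regard the $V_i$ as vector bundles on $M$. By the Poincar\'e--Birkhoff--Witt theorem, the weight spaces $\U_i$ also form vector bundles, and their ranks have generating function $(1-t)^{-1}\prod_j(1-t^j)^{-m_j}$. Let $w_i$ be the coefficient of $t^i$ in the statement of the theorem. Starting from $W_0=V_0$, we choose bundles $W_i$ of rank $w_i$ and isomorphisms
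\[
V_i\cong\bigoplus_{j\le i}\U_{i-j}\otimes W_j,\qquad 0\le i\le\mu .
\]
At the $i$th stage, the sum of the terms with $j<i$ has rank $h_i-w_i$. The space of injective linear maps $\R^{h_i-w_i}\to\R^{h_i}$ is $(w_i-1)$-connected, and $w_i\ge\dim M$. So this sum embeds in $V_i$, and we take $W_i$ to be a complement.

Each fiber of $V$ is now a truncated free module, and $\m_x$ acts faithfully because $W_0\ne0$. This is an overregular formal solution over $f_0$ with injective symbols. Also $\dim N_h\ge h_1+h_2>2\dim M$. Theorem \ref{thm:flag} follows from parts (c) and (d) of Theorem \ref{thm:main}, with $W$ a small neighborhood of the graph of $f_0$.

For example, $h=(1,8,27,70)$ serves for all compact $(2,3,5)$-manifolds with their full filtration.

The big cell of $N_h$ is the Carnot group $G_h$ of block unitriangular matrices. Approximating a constant map, we find that every compact filtered manifold embeds, with injective symbols, in a flat model that depends only on the ranks $m_j$. If $T^1M$ carries a metric $g$, the embedding can be made isometric. After a dilation, $g$ exceeds the metric induced from a left invariant one on $T^1G_h$. Extend the difference to a Riemannian metric on $M$, and realize it in $\R^q$ by Nash's theorem \cite{Nash}. The product map to the Carnot group $G_h\times\R^q$ then induces $g$.

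\subsection{The space of isotropic 2-planes}
Let $N=\Iso_2(\R^{2n})$ be the space of isotropic $2$-planes in a symplectic vector space, with its invariant distribution $D'$. Here $\n_1=U\otimes Q$ and $\n_2=\Sym^2U$, where $\dim U=2$ and $(Q,\alpha)$ is symplectic of dimension $2n-4$. The bracket is $[u\otimes q,u'\otimes q']=\alpha(q,q')\,uu'$. Let $M$ be filtered by $D\subset TM$, with $D$ of rank $r$. This example has step two, so the regularity condition is Gromov's. We include it for comparison with \cite{McM}, where $r=n=3$. In that case $\dim\n_1=4$ and $\dim\Hom(\m_1,\n_2)=9$, so no symbol is regular.

A linear map $\m_1\to\n_1$ is the same as a linear map $\iota\colon U^*\otimes\m_1\to Q$. Given $\varphi_2\colon\m_2\to\n_2$, define a skew form on $U^*\otimes\m_1$ by
\[
\sigma(\lambda\otimes X,\lambda'\otimes Y)=\bigl(\varphi_2[X,Y]\bigr)(\lambda,\lambda').
\]
The pair $(\iota,\varphi_2)$ is a homomorphism exactly when $\iota^*\alpha-\sigma$ is skew in $\lambda,\lambda'$. It is regular if $\iota$ is injective, since then $U\otimes Q\to U\otimes U\otimes\m_1^*$ is onto.

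Take $Q=U^*\otimes\m_1$. Let $\alpha$ be $\sigma$ plus a large multiple of the product of an area form on $U^*$ with an inner product on $\m_1$, so that $\alpha$ is nondegenerate. By Theorem \ref{thm:main}(a), every distribution of rank $r$ and corank at most three embeds locally in $\Iso_2(\R^{2r+4})$. In particular, the derived distribution of every $(2,3,5)$-manifold embeds locally in $\Iso_2(\R^{10})$.

There is a global statement as well. Let $M$ be compact and $2n\ge4r+\dim M+8$. Then a continuous map $f_0\colon M\to N$ is a uniform limit of Pfaffian embeddings with injective symbols if and only if $TM/D$ embeds in $f_0^*(TN/D')$. Necessity holds because nearby maps are homotopic. For sufficiency, use the bundle embedding as $\varphi_2$, and form $\sigma$ on $Y=U^*\otimes(D\oplus\R)$. Adding the canonical pairing makes $Y\oplus Y^*$ a symplectic bundle of rank $4r+4$. It embeds symplectically in $Q$ by obstruction theory, because the ranks differ by at least $\dim M$. This gives an overregular formal solution, and Theorem \ref{thm:main} applies.

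\subsection{The theorems of Darboux and Nash}
An isomorphism of Heisenberg algebras is regular, so Theorem \ref{thm:main}(a) contains Darboux's theorem for contact structures. This example also shows that regularity alone is not enough in part (c). Any two contact structures on $S^3$ are related by a regular formal solution, since their symbol bundles are trivial. A regular Pfaffian map between them would be a covering, and hence a contactomorphism. But not all of them are contactomorphic \cite{Ben}.

Finally, let $M$ be a Riemannian $k$-manifold, filtered by $T^1M=TM$. Let $N$ be the manifold of triples consisting of a point $x\in M$, a point of $\R^q$, and a linear isometry of $T_xM$ into $\R^q$. Let $\theta^i,\theta^i_j,\Theta^i_j$ be the coframe, connection and curvature forms of a local orthonormal frame of $M$. Complete the image of this frame to an orthonormal frame of $\R^q$. Write $\omega^i,\omega^a,\omega^i_j,\omega^a_i$ for its Euclidean forms, where $a$ is a normal index.

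Put $\sigma^i=\omega^i-\theta^i$ and $\sigma^i_j=\omega^i_j-\theta^i_j$, and define
\[
T^1N=\{\sigma^i=\sigma^i_j=\omega^a=0\},\qquad T^2N=\{\sigma^i=0\},\qquad T^3N=TN .
\]
Summing over repeated indices, we have
\[
d\sigma^i\equiv-\sigma^i_j\wedge\theta^j+\omega^a_i\wedge\omega^a\pmod{\sigma^1,\dots,\sigma^k},
\]
and on $T^1N$
\[
d\omega^a=-\omega^a_i\wedge\theta^i,\qquad d\sigma^i_j=\omega^a_i\wedge\omega^a_j-\Theta^i_j .
\]
So $N$ is a filtered manifold of step three. The Pfaffian sections of $N\to M$ are the $1$-jets of isometric immersions. The symbol of a section has the form $\omega^a_i=b^a_{ij}\theta^j$. It is a homomorphism exactly when $b$ is symmetric and satisfies the Gauss equation.

In excess one, $\partial$ maps the summand $\Hom(\R^k,\mathfrak{so}(k))$ of $C^1$ isomorphically onto $C^2$; this is the algebraic lemma behind the Levi-Civita connection. So the cocycles have dimension $k(q-k)$. They are all coboundaries, because $\partial$ is injective on the subspace $\{\theta^i=0\}$ of $\n_1$, which has this same dimension.

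In excess two, every element of $\Hom(\R^k,\R^k)$ is a cocycle. The coboundaries are spanned by the skew matrices and the matrices $(b^a_{ij})$. Hence the symbol is regular exactly when the normal vectors $b_{ij}$, for $i\le j$, are linearly independent. This is Nash's freeness condition. Parts (a) and (b) of Theorem \ref{thm:main} thus recover the local existence and the stability of free isometric immersions.

\end{document}
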